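\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}

\newcommand{\RR}{\mathbb{R}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\del}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\fra}{\mathfrak{a}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cT}{\mathcal{T}}
\DeclareMathOperator{\TV}{TV}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\begin{document}

\title[Growth of variation in ideal polytropic gases]{Unbounded growth of total variation in ideal polytropic gases, and its sharp threshold}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We ask whether the total variation of a 1-dimensional flow of an ideal polytropic gas can be bounded in terms of its initial variation. For every adiabatic constant $\gamma>1$ the answer is no. The failure occurs for exact, smooth solutions that stay uniformly close to a constant state, so no Glimm functional for large data exists. We also locate the point at which the bound is lost. If the variation of the specific entropy is less than $2\pi c_p$, then data with small variation in pressure and velocity have global solutions obeying Glimm's estimate. With entropy variation $2\pi c_p$, there are states of rest from which arbitrarily small perturbations grow to arbitrarily large total variation before any shock forms.
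\end{abstract}

\maketitle

\tableofcontents

\section{Introduction}

We study a priori bounds on the total variation for the Euler system \eqref{euler} of an ideal polytropic gas in one space dimension. Glimm's theorem \cite{gl} rests on such a bound, which holds when the initial variation is small. To treat large data in the same way one needs a measure of wave strength that is comparable to the total variation and does not increase in time. The search for such a measure was the motivation given by Chen, Endres and Jenssen \cite{cej} for their classification of all pairwise interactions. Any such measure would give an estimate
\begin{equation}\label{apriori}
	\TV U(\cdot,t)\leq \Phi\big(\TV U(\cdot,0)\big)\qquad\text{for all } t\geq 0,
\end{equation}
with $\Phi$ bounded on bounded sets, at least for solutions $U$ with values in a fixed compact set away from vacuum.

We prove that \eqref{apriori} is false for every $\gamma>1$, however small the neighborhood of a constant state in which the solutions are required to stay. Neither strong shocks nor vacuum play a role: our counterexamples are smooth. We also determine exactly how much entropy variation is needed.

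\begin{remark}
Each of our smooth solutions has finite variation on bounded sets. What fails is every bound in terms of the initial variation, already on the time interval $[0,1]$. We do obtain a single solution whose uniformly local variation becomes infinite in finite time (Corollary \ref{cor}). We do not construct finite-time blowup from data of finite variation on the whole line, and we make no claim about isentropic flow.
\end{remark}

The problem of BV bounds for large data has a long history; see \cite{br} for a recent account. Positive results require special structure. Nishida \cite{ni} treated isothermal flow, while Nishida and Smoller \cite{ns}, Liu \cite{liu} and Temple \cite{te} assumed that $\gamma-1$ is small compared with the reciprocal of the variation. Schochet \cite{sc} and Lewicka \cite{le} considered small perturbations of finitely many large waves, and Amadori and Corli \cite{ac} gave explicit bounds on the admissible variation of a stationary field in a model for multiphase flow. For the Euler system with large variation and small oscillation, Temple and Young \cite{ty1} obtained existence for long times, with a bound on the variation that grows exponentially in time.

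In the negative direction, Joly, M\'etivier and Rauch \cite{jmr} found arbitrarily large amplification of the variation for certain resonant $3\times3$ systems. Jenssen \cite{je} and Baiti and Jenssen \cite{bj} constructed systems whose solutions blow up. These examples are not the equations of gas dynamics. For isentropic gas flow, Chen and Jenssen \cite{cj} showed that there is essentially no scalar function of the state whose variation decreases in all pairwise interactions. Bressan, Chen and Zhang \cite{bcz1,bcz2} constructed front tracking approximations with unbounded variation, but in these the fronts are allowed to move with incorrect speeds. The difficulty with exact solutions is that genuine nonlinearity spreads rarefactions and turns compressions into shocks, and the resulting cancellation works against any growth.

The closest earlier result is linear. Beli, Ignat and Zuazua \cite{biz} showed that an $L^1$ estimate for $v_{tt}=(a(x)v_x)_x$ holds uniformly over coefficients with $\TV\log a\leq V$ precisely when $V<2\pi$. The number $2\pi$ in our theorems is theirs. In the form needed here, the linear statement is an instance of the phenomenon of Wiener and Pitt \cite{wp}, and we include a short proof.

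Let us explain why the linear result does not decide \eqref{apriori}, and what is added. Suppose a layer of varying entropy multiplies the variation of an infinitesimal sound wave by a large factor $A$. Linearization then gives solutions whose acoustic variation grows from $\eta$ to $A\eta$, but only for $\eta$ so small that $A\eta\ll1$. This is consistent with \eqref{apriori}. We need to keep $\eta$ fixed as $A\to\infty$. This requires a long wave train, which must travel a long way to the layer and then away from it, without breaking. Three observations make this possible.
\begin{itemize}
\item The incoming train can be \emph{monotone}, a staircase of small compressions. A compression only spreads when it is followed backward in time, so it can be delivered from any distance with any prescribed shape.
\item The outgoing train oscillates, but the part emitted at time $t$ only has to survive until the final time $T$. It may therefore have slope $\sigma/(T-t)$, with $\sigma$ as small as we please. Since $\int dt/(T-t)$ diverges, such a train can carry any amount of variation.
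\item The staircase changes the pressure in the layer by an amount that is not negligible. In an ideal gas this multiplies all sound speeds in the layer by the same factor, and can be compensated exactly by a change of phase.
\end{itemize}
The solution is built from the transmitted signal, by solving the equations with $x$ as the evolution variable. This way of treating a rough entropy field is borrowed from Temple and Young \cite{ty2}.

In Section \ref{bckgr} we write the Euler system in suitable variables. Section \ref{results} contains the interaction estimate and the statements of our results. Theorem \ref{below}, on entropy variation below the threshold, is proved in Section \ref{pf_below}. Theorem \ref{above}, the main result, is proved in Sections \ref{pf_lin} and \ref{pf_nonlin}, and its corollary in Section \ref{pf_cor}. Two auxiliary lemmas are deferred to Section \ref{aux}.

\section{The Euler system, wave curves, and shock-free flow}\label{bckgr}

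\subsection{The 1-d Euler system for an ideal gas}
In a Lagrangian coordinate $x$ the equations are
\begin{equation}\label{euler}
	\tau_t-u_x=0,\qquad u_t+p_x=0,\qquad
	\Big(\frac{p\tau}{\gamma-1}+\frac{u^2}{2}\Big)_t+(up)_x=0,
\end{equation}
with specific volume $\tau$, velocity $u$, pressure $p$, and $\gamma>1$. The specific entropy is $S=c_v\log(p\tau^\gamma)$, and $c_p=\gamma c_v$. An entropy solution is a weak solution with $S_t\geq0$.

We fix a constant \emph{reference state}, with entropy $\bar S$. After a Galilean transformation and a choice of units it is $(\tau,u,p)=(\gamma,0,1)$. Set
\[
	\zeta:=-\frac{S-\bar S}{c_p},\qquad z:=e^{\zeta/2},\qquad
	q:=\frac{2\gamma}{\gamma-1}\Big(p^{\frac{\gamma-1}{2\gamma}}-1\Big),\qquad
	c(q):=p^{\frac{\gamma+1}{2\gamma}}.
\]
Then $\tau=\gamma p^{-1/\gamma}e^{-\zeta}$ and $dp=c(q)\,dq$, and the Lagrangian sound speed is the product $z\,c(q)$. At constant pressure, $\zeta$ is the logarithm of the density up to an additive constant. Every profile $\zeta(x)$, together with $p=1$ and $u=0$, is a stationary solution. We fix $\eta_0=\eta_0(\gamma)>0$ such that
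\begin{equation}\label{eta0}
	\tfrac12\leq c(q)\leq 2\qquad\text{for } |q|\leq 4\eta_0 .
\end{equation}
We write $U=(\zeta,p,u)$ and $\TV U=\TV\zeta+\TV p+\TV u$. On compact sets of non-vacuum states this is comparable to the variation of the conserved quantities.

\subsection{Wave curves}\label{curves}
Let $[\,\cdot\,]$ denote the right value minus the left value. Across a contact $[q]=[u]=0$, and we define its \emph{strength} as $h:=\frac14[\zeta]$. Thus $z_{r}/z_{l}=e^{2h}$. Backward and forward waves are called \emph{acoustic}, and their strength is $[q]/(z_lz_r)^{1/4}$. Across a rarefaction
\begin{equation}\label{acoustic}
	[\zeta]=0,\qquad [u]=\mp[q]/z,
\end{equation}
with the upper sign for backward waves. Across a shock \eqref{acoustic} holds up to errors $O(|[q]|^3)$. The wave curves are $C^2$ with Lipschitz second derivatives. See \cite{cej,sm} for these facts.

\subsection{Shock-free flow}
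A \emph{shock-free solution} consists of a profile $\zeta=\zeta(x)$ of bounded variation and Lipschitz functions $q,u$ satisfying
\begin{equation}\label{qu}
	u_t+c(q)q_x=0,\qquad q_t+z(x)^2c(q)u_x=0
\end{equation}
almost everywhere. The first two equations of \eqref{euler} are then satisfied. So is the third, because the internal energy $e$ obeys $e_t=-p\tau_t$ when $S_t=0$. Hence a shock-free solution is an entropy solution.

In a region where $\zeta=0$, the Riemann invariants $w_\pm:=q\pm u$ satisfy
\begin{equation}\label{inv}
	\del_tw_\pm\pm c(q)\del_xw_\pm=0 .
\end{equation}
We shall use Lax's identity \cite{lax}. Put $y_\pm:=c(q)^{-1/2}\del_tw_\pm$ and $\kappa:=c'/(2\sqrt c\,)>0$. Along a forward characteristic $dq/dt=\del_tw_-$, and along a backward one $dq/dt=\del_tw_+$. Differentiating \eqref{inv} in $t$ therefore gives $dy_\pm/dt=\kappa y_\pm^2$ along $dx/dt=\pm c$, that is,
\begin{equation}\label{riccati}
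	y_\pm(t)=\frac{y_\pm(s)}{1-y_\pm(s)\int_s^t\kappa\,dt'}\,.
\end{equation}
This holds for $C^1$ solutions. Compression corresponds to $y_\pm>0$.

\section{Pairwise interactions and summary of results}\label{results}

\subsection{Pairwise interactions}
The interactions that matter here are those of an acoustic wave with a contact (Group II in \cite{cej}). Let a forward wave of strength $\alpha$ meet a contact of strength $h$. Solving the linear relations \eqref{acoustic} we find that, to first order in $\alpha$, the transmitted and reflected waves have strengths
\begin{equation}\label{linear_int}
	\alpha\sech h\qquad\text{and}\qquad -\alpha\tanh h .
\end{equation}
In the Glimm scheme we need the following combined estimate. The contact need not be weak.

\begin{lemma}\label{interaction}
Consider, from left to right, a forward wave $\alpha$, a backward wave $\beta$, a contact $h$, and a forward wave $\alpha'$. Assume that all states lie in a fixed compact set of non-vacuum states, and that $\alpha,\beta,\alpha'$ are small. Let $\beta^*,h^*,\alpha^*$ be the strengths in the Riemann problem defined by the extreme states. Then
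\[
	|\beta^*-\beta+\alpha\tanh h|+|h^*-h|+|\alpha^*-\alpha'-\alpha\sech h|
	\leq C\big(D+|h\alpha|(|\alpha|+|\alpha'|)\big).
\]
Here $D=|\alpha\beta|$ if neither $\alpha$ nor $\alpha'$ is a shock, and $D=|\alpha\beta|+|\alpha\alpha'|$ otherwise.
\end{lemma}

\begin{proof}
Let $E(\alpha,\beta,h,\alpha')$ be the vector of the three quantities to be estimated. By the implicit function theorem it has Lipschitz second derivatives. It vanishes for $\alpha=0$, so
\[E(\alpha,\beta,h,\alpha')-E(\alpha,0,h,\alpha')=O(|\alpha\beta|).\]
By \eqref{linear_int}, $\del_\alpha E(0,0,h,0)=0$ for all $h$. Hence $\del_hE(\alpha,0,h,\alpha')=O(|\alpha|(|\alpha|+|\alpha'|))$, and
\[E(\alpha,0,h,\alpha')-E(\alpha,0,0,\alpha')=O\big(|h\alpha|(|\alpha|+|\alpha'|)\big).\]
Finally, $E(\alpha,0,0,\alpha')$ vanishes if $\alpha\alpha'=0$ or if both waves are rarefactions. It is therefore $O(D)$.
\end{proof}

\subsection{Summary of results}
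Throughout, $\gamma>1$ is arbitrary. Note that $\TV\zeta\leq V$ means $\TV S\leq Vc_p$. We start below the threshold.

\begin{theorem}[Entropy variation less than $2\pi c_p$]\label{below}
Let $0\leq V<2\pi$. There are constants $\eta_1,C>0$, depending only on $\gamma$ and $V$, with the following property. Suppose the data tend to the reference state as $x\to+\infty$ and satisfy
\[\TV\zeta_0\leq V,\qquad \eta:=\TV p_0+\TV u_0\leq\eta_1 .\]
Then the Glimm scheme yields a global entropy solution, and for all $t\geq0$
\[\TV p(\cdot,t)+\TV u(\cdot,t)\leq C\eta,\qquad \TV\zeta(\cdot,t)\leq V+C\eta .\]
\end{theorem}

For $V,\delta>0$ define the set of entropy profiles
\[
	X=X(V,\delta):=\{\zeta:\RR\to\RR\ \,|\ \,\zeta=0\text{ outside }[0,1],\ \ \TV\zeta\leq V,\ \ |\zeta|\leq\delta\}.
\]
By Helly's theorem $X$ is compact in the $L^1$ metric, and so it is a Baire space. Our main result is the following.

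\begin{theorem}[Entropy variation at least $2\pi c_p$]\label{above}
Let $V\geq2\pi$ and $\delta>0$. Then:
\begin{itemize}
\item[(i)] There is a dense $G_\delta$ set of profiles $\zeta\in X(V,\delta)$ with the following property. For all $\eta>0$ and $N>0$ there are a time $T$ and a shock-free solution on $\RR\times[0,T]$, with entropy profile $\zeta$, such that
\begin{equation}\label{growth}
	\TV p(\cdot,0)+\TV u(\cdot,0)\leq\eta,\qquad
	\sup_{\RR\times[0,T]}\big(|p-1|+|u|\big)\leq\eta,\qquad
	\TV u(\cdot,T)\geq N .
\end{equation}
\item[(ii)] For all $\eta>0$ and $N>0$ there is a $C^\infty$ solution on $\RR\times[0,1]$, with $\TV\zeta\leq V$ and $|\zeta|\leq\delta$, for which \eqref{growth} holds with $T=1$. It equals the reference state for $x\geq4$, and it is constant, with $\zeta=0$, for $x\leq-4$.
\end{itemize}
\end{theorem}

In part (i) the profile is independent of $\eta$ and $N$. Thus a single state of rest is unstable in BV, and the instability does not saturate at any level.

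\begin{corollary}\label{cor}
Let $\mathcal K$ be any neighborhood of the reference state, and let $M>2\pi$. Let $\mathcal S$ be the set of smooth solutions on $\RR\times[0,1]$ with values in $\mathcal K$ and with $\TV U(\cdot,0)\leq M$. Then:
\begin{itemize}
\item[(i)] $\sup_{U\in\mathcal S}\TV U(\cdot,1)=\infty$. Hence there is no functional on $\mathcal K$-valued BV functions that is non-increasing along smooth solutions and has the same bounded sets as the total variation.
\item[(ii)] There is no constant $C$ such that $\|U(\cdot,t)-U'(\cdot,t)\|_{L^1}\leq C\|U(\cdot,0)-U'(\cdot,0)\|_{L^1}$ for all $U,U'\in\mathcal S$ and $t\in[0,1]$.
\item[(iii)] There is a smooth solution on $\RR\times[0,1]$, with values in $\mathcal K$, such that
\[\sup_x\TV\big(U(\cdot,0);[x,x+1]\big)\leq M,\qquad \sup_x\TV\big(u(\cdot,1);[x,x+1]\big)=\infty .\]
\end{itemize}
\end{corollary}

\begin{remark}
A smooth solution is the only entropy solution with its data among those with values in a compact set of non-vacuum states \cite[Chapter V]{da}. Also, the variation is lower semicontinuous in $L^1$. Thus (i) rules out an estimate \eqref{apriori} for every approximation scheme that converges to such entropy solutions. Since $\mathcal K$ is arbitrary, it also shows that a bound depending only on the initial variation is impossible in the small-oscillation regime of \cite{ty1}.
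\end{remark}

\section{Proof of Theorem \ref{below}}\label{pf_below}

We use the Glimm scheme in its standard form \cite{gl}, \cite[Chapter 19]{sm}, with one non-zero sampling number for each time step. Contacts are stationary. If the sampling number is positive, the waves entering a diamond are therefore those of Lemma \ref{interaction}. If it is negative, they are the mirror image. In either case exactly one contact, possibly of strength zero, enters each diamond.

\subsection{The functional}
Choose $\mu>0$ such that
\[\mu+(1+\mu)\big(\tfrac V4+\mu\big)\leq\tfrac\pi2-\mu .\]
This is possible because $V<2\pi$. Given a mesh curve, let $\Theta$ be the sum of $|h|$ over the contacts that cross it. To each acoustic wave crossing it assign the angle
\[\varphi:=\mu+(1+\mu)\sum_{\text{contacts to its left}}|h| .\]
Define
\[
	W:=\sum_{\text{forward}}|\alpha|\cos\varphi+\sum_{\text{backward}}|\beta|\sin\varphi .
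\]
Let $Q$ be Glimm's potential for the acoustic waves alone. It is the sum of the absolute values of the products of strengths over all approaching pairs. A pair is approaching if it consists of a forward wave to the left of a backward wave, or of two waves of the same family at least one of which is a shock.

We assume inductively that $\Theta\leq\frac V4+\mu$ and that $W$ is small. Then $\mu\leq\varphi\leq\frac\pi2-\mu$, so $W$ is comparable to the total acoustic strength. It follows that all states lie in a compact set depending only on $\gamma$ and $V$. This fixes the CFL condition and the constants $C$ below.

\subsection{The change across a diamond}
Consider the waves of Lemma \ref{interaction}, and put $e:=D+|h\alpha|(|\alpha|+|\alpha'|)\leq D+C|h\alpha|W$. The waves $\alpha$ and $\beta$ have a common angle $\varphi_-$, and $\alpha'$ has the angle $\varphi_+=\varphi_-+(1+\mu)|h|$. Since the sine increases on $[0,\frac\pi2]$, we have $\cos\varphi_--\cos\varphi_+\geq(1+\mu)|h|\sin\varphi_-$. Together with $|\tanh h|\leq|h|$ and $\sech h\leq1$ this gives
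\begin{equation}\label{weights}
	|\tanh h|\sin\varphi_-+\sech h\,\cos\varphi_+-\cos\varphi_-\leq-\mu|h|\sin\mu .
\end{equation}
In the mirror case we use $\sin\varphi_+-\sin\varphi_-\geq(1+\mu)|h|\cos\varphi_+$ instead, which gives
\[
	|\tanh h|\cos\varphi_++\sech h\,\sin\varphi_--\sin\varphi_+\leq-\mu|h|\sin\mu .
\]
Replacing $h$ by $h^*$ changes each angle by at most $Ce$, and so changes $W$ by at most $CWe$. Lemma \ref{interaction} and \eqref{weights} now yield
\[
	\Delta W\leq-\mu\sin\mu\,|h\alpha|+CD+C|h\alpha|W .
\]
Lemma \ref{interaction} also shows that $\beta^*-\beta$ and $\alpha^*-\alpha-\alpha'$ are $O(D+|h\alpha|)$. Glimm's estimate for the potential therefore reads
\[
	\Delta Q\leq-D+CW\big(D+|h\alpha|\big).
\]
Choose first $K$ large and then the bound on $W$ small. We obtain, for some $c_0>0$,
\begin{equation}\label{decrease}
	\Delta(W+KQ)\leq-c_0\big(D+|h\alpha|\big),\qquad \Delta\Theta\leq C\big(D+|h\alpha|\big).
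\end{equation}

\subsection{Conclusion}
In each initial Riemann problem the acoustic strengths are $O(|[p]|+|[u]|)$, and $h=\frac14[\zeta]+O(|[p]|+|[u]|)$. Thus initially $W+KQ\leq C\eta$ and $\Theta\leq\frac V4+C\eta$. By \eqref{decrease} the same bounds hold on all later mesh curves, with a larger $C$. For small $\eta_1$ this closes the induction.

The approximate solutions therefore satisfy
\[\TV p+\TV u\leq CW\leq C\eta,\qquad \TV\zeta\leq4\Theta+CW\leq V+C\eta .\]
By Glimm's compactness and consistency argument, for almost every sampling sequence a subsequence converges to an entropy solution. The limit obeys the same bounds. \qed

\section{Proof of Theorem \ref{above}: amplifying profiles}\label{pf_lin}

\subsection{The linear problem}
Let $\zeta\in X$. The linearization of \eqref{qu} at $q=u=0$, with time variable $\theta$, is
\begin{equation}\label{lin}
	\hat q_x+\hat u_\theta=0,\qquad \hat u_x+z(x)^{-2}\hat q_\theta=0,\qquad 0\leq x\leq1 .
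\end{equation}
All trigonometric polynomials below are real and have period $1$ unless a rescaling or translation is indicated, and $\langle\cdot\rangle$ denotes the mean. Given such a polynomial $f(\theta)$, solve \eqref{lin} with
\begin{equation}\label{lin_data}
	\hat q(1,\theta)=\hat u(1,\theta)=\tfrac12f(\theta),
\end{equation}
and define
\[\cT_\zeta f:=\hat q(0,\cdot)+\hat u(0,\cdot).\]
Thus $\cT_\zeta f$ is the signal that must enter the layer $[0,1]$ from the left if $f$ is to leave it on the right, with nothing entering from the right.

For each frequency $\omega$, \eqref{lin} is a linear ODE in $x$ with bounded coefficients. Hence $\cT_\zeta$ is a Fourier multiplier, whose symbol $\cT_\zeta(\omega)$ depends continuously on $\zeta\in X$. Since $\cT_\zeta(0)=1$, we have $\langle\cT_\zeta f\rangle=\langle f\rangle$.

For $A>0$, let $\cO_A$ be the set of $\zeta\in X$ for which there is a trigonometric polynomial $f$ with
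\begin{equation}\label{amp}
	g:=\cT_\zeta f>0\ \text{ everywhere},\qquad \langle f\rangle=\langle g\rangle=1,\qquad \langle|f|\rangle>A .
\end{equation}
In the application $f$ and $g$ will be time derivatives of signals. So \eqref{amp} says that a monotone signal is converted into one with more than $A$ times its variation.

\begin{proposition}\label{dense}
If $V\geq2\pi$, then $\cO_A$ is open and dense in $X(V,\delta)$ for every $A$.
\end{proposition}

\subsection{Layered profiles}
Let $\zeta\in X$ be a step function with contacts of strengths $h_1,\dots,h_n$ at $0<x_1<\dots<x_n<1$. Put $\xi(x):=\int_0^xdx'/z(x')$ and $\xi_j:=\xi(x_j)$. Between two contacts, a solution of \eqref{lin} with frequency $\omega$ has the form
\[
	\hat q=z^{1/2}\big(Fe^{-i\omega\xi}+Be^{i\omega\xi}\big)e^{i\omega\theta},\qquad
	\hat u=z^{-1/2}\big(Fe^{-i\omega\xi}-Be^{i\omega\xi}\big)e^{i\omega\theta},
\]
with constants $F,B$. Continuity of $\hat q$ and $\hat u$ at $x_j$ means that
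\begin{equation}\label{Mj}
	\binom{F}{B}_{\!\text{left}}=M_j\binom{F}{B}_{\!\text{right}},\qquad
	M_j:=\begin{pmatrix}\cosh h_j& s_j\sinh h_j\\ s_j^{-1}\sinh h_j&\cosh h_j\end{pmatrix},
\end{equation}
where $s_j=e^{2i\omega\xi_j}$. Let $\fra(s_1,\dots,s_n)$ be the upper left entry of $M_1\cdots M_n$, regarded as a function on the torus $|s_1|=\dots=|s_n|=1$. The condition \eqref{lin_data} says that $B=0$ near $x=1$. Therefore
\begin{equation}\label{symbol}
	\cT_\zeta(\omega)=e^{i\omega\xi(1)}\,\fra\big(e^{2i\omega\xi_1},\dots,e^{2i\omega\xi_n}\big).
\end{equation}
By Lemma \ref{wiener}, $1/\fra=\sum_{k\in\ZZ^n}b_ks^k$ with real, absolutely summable coefficients. We write $\|1/\fra\|:=\sum_k|b_k|$.

\begin{lemma}\label{step}
If $1,\xi_1,\dots,\xi_n$ are linearly independent over the rationals and $\|1/\fra\|>A$, then $\zeta\in\cO_A$.
\end{lemma}

\begin{proof}
On the circle $\RR/\ZZ$ let $\nu$ be the measure with an atom of mass $b_k$ at the point $\xi(1)-2\sum_jk_j\xi_j$, for each $k$. These points are distinct, so the total variation of $\nu$ is $\|1/\fra\|$. By \eqref{symbol}, convolution with $\nu$ inverts $\cT_\zeta$ on trigonometric polynomials.

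Let $\mathcal F_m$ be the Fej\'er kernel, and put $g_m:=(1-\frac1m)\mathcal F_m+\frac1m$ and $f_m:=\nu*g_m$. Then $\cT_\zeta f_m=g_m>0$ and $\langle g_m\rangle=1$. Also $f_m\,d\theta\rightharpoonup\nu$, so that $\liminf\langle|f_m|\rangle\geq\|1/\fra\|>A$.
\end{proof}

\subsection{Proof of Proposition \ref{dense}}
For a fixed $f$, the polynomial $\cT_\zeta f$ depends continuously on $\zeta$ in the sup norm. Hence $\cO_A$ is open.

Put $\vartheta:=V/4\geq\pi/2$, and choose $\lambda\in(0,1)$ with $|\cos\lambda\vartheta|<1/(2A)$. By Lemma \ref{wiener} there is an $h_0>0$ such that $\|1/\fra\|>A$ whenever
\begin{equation}\label{hj}
	\sum_j|h_j|=\vartheta,\qquad \max_j|h_j|\leq h_0 .
\end{equation}
Any $\zeta\in X$ can be approximated in $L^1$ by step functions in $X$ that vanish near $x=0$ and $x=1$. We modify such a function three times, each time by an arbitrarily small amount in $L^1$ and without leaving $X$. First we replace each jump by a monotone sequence of nearby jumps with $|h_j|\leq h_0$. Next we insert small square bumps near $x=0$ until the variation equals $V$. Now \eqref{hj} holds. Finally we move the $x_j$ so that $1,\xi_1,\dots,\xi_n$ become rationally independent. This is possible because $(x_j)\mapsto(\xi_j)$ is a linear bijection. By Lemma \ref{step} the resulting profile lies in $\cO_A$. \qed

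\section{Proof of Theorem \ref{above}: the nonlinear solution}\label{pf_nonlin}

The point of the next proposition is that $\eta_0$, defined in \eqref{eta0}, does not depend on $A$ or $\zeta$.

\begin{proposition}\label{transfer}
Let $\zeta\in\cO_A\subset X(V,\delta)$ and $0<\eta\leq\eta_0$. There are a time $T\geq1$ and a shock-free solution on $\RR\times[0,T]$, with entropy profile $\zeta$, such that
\[
	\TV q(\cdot,0)+\TV u(\cdot,0)\leq2\eta,\qquad \sup\big(|q|+|u|\big)\leq2\eta,\qquad
	\TV u(\cdot,T)\geq\tfrac12A\eta .
\]
The pair $(q,u)$ vanishes for $x\geq4T$ and is constant for $x\leq-4T$. If $\zeta$ is smooth, so is the solution.
\end{proposition}

The proof occupies Sections \ref{signal}--\ref{left}.

\subsection{The transmitted signal}\label{signal}
Let $f$ and $g$ be as in \eqref{amp}. Put $\Lambda:=2e^{V/2}$, which bounds the time sound needs to cross the layer. We use two parameters. The first, $\sigma\in(0,1)$, will be chosen small depending only on $\gamma$, $V$ and $f$. The second, $L$, is then taken large. Constants in $O(\cdot)$ are independent of $L$. The constants $K_1$ and $K_2$ depend only on $\gamma$, $V$ and $f$. Define
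\[
	T:=L\sinh\frac\eta\sigma,\qquad \eps(t):=\frac{\sigma}{\sqrt{(T-t)^2+L^2}}\,.
\]
Then
\begin{equation}\label{eps}
	\int_0^T\eps\,dt=\eta,\qquad \eps\leq\frac1L,\qquad |\eps'|\leq\frac\eps L,\qquad
	\eps(t)\,(T+1-t)\leq2\sigma\quad(L\geq1).
\end{equation}
Let $\psi$ be smooth, with $0\leq\psi\leq1$ and $|\psi'|\leq2$, equal to $1$ on $[\Lambda+2,T+\Lambda+1]$, and equal to $0$ outside $[\Lambda+1,T+\Lambda+2]$. Define a signal $w(t)$ and a phase $\theta(t)$ by
\begin{equation}\label{ode}
	w'=\psi\,\eps\,f(\theta),\qquad \theta'=c(w/2),\qquad w(0)=\theta(0)=0 .
\end{equation}
The second equation adapts the phase to the current pressure.

As long as $|w|\leq2\eta$, the phase runs through one period in time at most $2$. During this time $\eps$ and $\theta'$ change by factors $1+O(1/L)$. We sum over the periods. Those that are incomplete, or on which $\psi$ is not constant, are bounded in number, and each contributes $O(1/L)$. Since $\int_\RR\psi\eps\,dt=\eta+O(1/L)$, we find for $F=f$ and for $F=|f|$ that
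\[
	\int_0^t\psi\,\eps\,F(\theta)\,ds=\langle F\rangle\int_0^t\psi\,\eps\,ds+O(1/L),
\]
uniformly in $t\geq0$. Taking $F=f$ shows that, for large $L$, \eqref{ode} has a global solution. Moreover
\begin{equation}\label{w}
	|w|\leq\eta+O(1/L),\qquad w(T)=\eta+O(1/L),\qquad
	\TV\big(w;[0,T]\big)=\langle|f|\rangle\,\eta+O(1/L).
\end{equation}

\subsection{The layer $0\leq x\leq1$}
We apply Lemma \ref{sideways} with the data $q=u=w/2$ on $x=1$. By \eqref{eps} and \eqref{ode}, the function $m$ of that lemma satisfies $m(t)\leq K_1\eps(t)$ for large $L$, and $m(t)=0$ for $t\leq1$. Hence the lemma applies when $L$ is large. By its part (a), the solution vanishes for $t\leq1$, and
\begin{equation}\label{layer}
	(q,u)(x,t)=\tfrac12\big(w(t),w(t)\big)+O(1/L),\qquad |\del_tw_\pm(0,t)|\leq K_2\,\eps(t).
\end{equation}

Now let $t_1\in[2\Lambda+2,T+1]$ and $c_1:=c(w(t_1)/2)$. For $|s-t_1|\leq\Lambda$ we have $\psi(s)=1$, $\eps(s)=\eps(t_1)(1+O(1/L))$, and $\theta'(s)=c_1+O(1/L)$. Thus
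\[
	w'(s)=\eps(t_1)\Big(f\big(\theta(t_1)+c_1(s-t_1)\big)+O(1/L)\Big).
\]
We apply part (b) of Lemma \ref{sideways} to the solution of \eqref{lin}--\eqref{lin_data}, multiplied by $\eps(t_1)$ and translated in $\theta$ by $\theta(t_1)-c_1t_1$. Since $m(t_1)^2=O(\eps(t_1)/L)$, the result is
\[
	\del_tw_+(0,t_1)=\eps(t_1)\big(g(\theta(t_1))+O(1/L)\big).
\]
As $\min g>0$, we conclude that for large $L$
\begin{equation}\label{monotone}
	\del_tw_+(0,t)>0\qquad\text{for } 2\Lambda+2\leq t\leq T+1 .
\end{equation}
In other words, the wave entering the layer is a pure compression, apart from a short initial part.

\subsection{The region $x\geq1$}
Here we take the forward simple wave
\[
	w_-=0,\qquad w_+=w(s)\quad\text{on the line}\quad x=1+c\big(w(s)/2\big)(t-s),\quad s\leq t\leq T .
\]
On these lines $\del x/\del s=-c+\frac12c'\,w'(s)(t-s)$. By \eqref{eps}, $|w'(s)|(t-s)\leq2\sigma\max|f|$. For small $\sigma$ we therefore have $\del x/\del s\leq-\frac14$, and the simple wave is smooth up to time $T$. It vanishes at $t=0$ and for $x\geq1+2T$.

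On the half-line $x\geq1$, $t=T$, the function $u=w_+/2$ is a reparametrization of $w/2$ on $[0,T]$. By \eqref{w} and \eqref{amp}, for large $L$,
\begin{equation}\label{final}
	\TV u(\cdot,T)\geq\tfrac12\langle|f|\rangle\eta+O(1/L)\geq\tfrac12A\eta .
\end{equation}

\subsection{The region $x\leq0$}\label{left}
Here the incoming wave crosses the reflected one. Let $0\leq\psi_1(t)\leq1$ be smooth, equal to $1$ for $t\leq T$ and to $0$ near $t=T+1$. Put
\[W_\pm(t):=\int_0^t\psi_1(s)\,\del_tw_\pm(0,s)\,ds,\]
so that $W_\pm(t)=w_\pm(0,t)$ for $t\leq T$. By \eqref{w}, \eqref{layer} and \eqref{monotone},
\begin{equation}\label{Wpm}
	\sup|W_-|=O(1/L),\qquad \TV\big(W_+;[0,T+1]\big)=\eta+O(1/L).
\end{equation}
We solve \eqref{inv} in the strip $x\leq0$, $0\leq t\leq T+1$, with $-x$ as the evolution variable, subject to
\[
	w_\pm(0,t)=W_\pm(t),\qquad w_-(x,0)=0,\qquad w_+(x,T+1)=W_+(T+1).
\]
As $x$ decreases, backward characteristics enter the strip through $t=0$, and forward characteristics enter through $t=T+1$. This is therefore a standard mixed problem. The compatibility conditions hold to all orders, since $W_\pm$ are constant near both endpoints. It has a $C^1$ solution, smooth if the data are, which continues as long as $w_\pm$ and their first derivatives stay bounded \cite{ly}.

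The invariants $w_\pm$ take only values of $W_\pm$, so \eqref{eta0} applies. We bound their derivatives by \eqref{riccati}. On characteristics that enter through $t=0$ or $t=T+1$, the corresponding $y_\pm$ is zero. Consider a characteristic that meets $x=0$ at time $s$. There are three cases.
\begin{itemize}
\item A backward characteristic is followed for $s\leq t\leq T+1$. By \eqref{layer} and \eqref{eps}, $|y_-(s)|(T+1-s)\leq4K_2\sigma$. For small $\sigma$ the denominator in \eqref{riccati} is at least $\frac12$.
\item A forward characteristic with $s\geq2\Lambda+2$ is followed for $0\leq t\leq s$. By \eqref{monotone}, $y_+(s)\geq0$, so the denominator is at least $1$.
\item For a forward characteristic with $s\leq2\Lambda+2$, the time interval is bounded and $y_+(s)=O(1/L)$. The denominator is at least $\frac12$ for large $L$.
\end{itemize}
Hence the solution exists in the whole strip. It is constant for $x\leq-2(T+1)$. At $t=0$ we have $w_-=0$, while $w_+(\cdot,0)$ is a reparametrization of $W_+$.

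We now join the three pieces for $0\leq t\leq T$. They agree on $x=0$ and $x=1$, so together they form a shock-free solution. If $\zeta$ is smooth, then so is each piece, and the equations determine all derivatives on $x=0$ and $x=1$ from the common traces. The solution is then smooth.

At $t=0$ the pair $(q,u)$ vanishes for $x\geq0$, and $q=u=w_+/2$ for $x\leq0$. By \eqref{Wpm}, $\TV q(\cdot,0)+\TV u(\cdot,0)=\eta+O(1/L)$. Since $|q|+|u|=\max(|w_+|,|w_-|)$, the estimates \eqref{w}, \eqref{layer} and \eqref{Wpm} give $|q|+|u|\leq\eta+O(1/L)$ everywhere. Together with \eqref{final} this proves Proposition \ref{transfer}. \qed

\subsection{Proof of Theorem \ref{above}}
By Proposition \ref{dense} and Baire's theorem, $\bigcap_{A=1}^\infty\cO_A$ is a dense $G_\delta$ subset of $X$. Let $\zeta$ belong to it. Given $\eta$ and $N$, apply Proposition \ref{transfer} with $\eta':=\min(\eta/4,\eta_0)$ in place of $\eta$, and with $A\geq2N/\eta'$. Since $dp/dq=c\leq2$, this gives \eqref{growth}, and part (i) follows.

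Smooth profiles are dense in $X$, as one sees by mollifying step functions that vanish near $0$ and $1$. The non-empty open set $\cO_A$ therefore contains a smooth profile. We apply Proposition \ref{transfer} to it in the same way and rescale $(x,t)$ by the factor $1/T$. This preserves \eqref{euler} and all variations, and proves part (ii). \qed

\begin{remark}
For $0<V<2\pi$, letting $\lambda\uparrow1$ in Lemma \ref{wiener} shows that $\cO_A$ is non-empty for every $A<1/\cos(V/4)$. By Proposition \ref{transfer}, the constant $C$ in Theorem \ref{below} must therefore grow at least like $(2\pi-V)^{-1}$ as $V\uparrow2\pi$.
\end{remark}

\section{Proof of Corollary \ref{cor}}\label{pf_cor}

We use Theorem \ref{above}(ii) with $V=2\pi$. We take $\delta$ and $\eta$ so small that the solutions have values in $\mathcal K$ and $2\pi+2\eta\leq M$. Letting $N\to\infty$ gives (i).

For (ii), let $U$ be one of these solutions. It extends smoothly a little beyond $t=1$, and $U(\cdot,\cdot+s)\in\mathcal S$ for small $s>0$. If the estimate in (ii) held for this pair, then dividing by $s$ and letting $s\downarrow0$ would give $\|U_t(\cdot,1)\|_{L^1}\leq C\|U_t(\cdot,0)\|_{L^1}$. By \eqref{qu} and $\zeta_t=0$, the norm $\|U_t(\cdot,t)\|_{L^1}$ is comparable to $\TV p(\cdot,t)+\TV u(\cdot,t)$, with constants independent of $N$. This contradicts \eqref{growth} for large $N$.

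For (iii) we choose solutions $U_k$, $k=1,2,\dots$, from Theorem \ref{above}(ii), with $2^{-k}\eta$ in place of $\eta$ and with $N=k$. For $k\geq2$ we take the constant left state of $U_{k-1}$ as the reference state of $U_k$. If $\eta$ is small, the corresponding changes of units involve only factors between $\frac12$ and $2$. So $U_k$ is constant on each side of $[-8,8]$. We translate $U_k$ by $-20k$ and join the translates. Every unit interval meets at most one of the translates of $[-8,8]$, so for small $\eta$ its initial variation is at most $M$. The $k$th translate contains a unit interval on which $u(\cdot,1)$ has variation at least $k/32$. \qed

\section{Auxiliary results}\label{aux}

\subsection{The polynomial $\fra$ and its reciprocal}
Recall that $\fra(s)$ is the upper left entry of the product $M_1\cdots M_n$ of the matrices in \eqref{Mj}.

\begin{lemma}\label{wiener}
The function $1/\fra$ has real, absolutely summable Fourier coefficients on the torus. For $\vartheta>0$ and $0<\lambda<1$ there is a constant $K=K(\vartheta,\lambda)$, independent of $n$, such that whenever $\sum_j|h_j|=\vartheta$,
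\[
	1\leq\|1/\fra\|\,\big(|\cos\lambda\vartheta|+Kh_*\big),\qquad h_*:=\max_j|h_j| .
\]
\end{lemma}

\begin{proof}
The matrices $M_j$ belong to the group $SU(1,1)$. Hence $|\fra|\geq1$ on the torus, and $1/\fra$ is real analytic. Multiplying out the matrices we find
\begin{equation}\label{expand}
	\fra=\sum_ma_ms^m=\sum_J\ \prod_{j\in J}\sinh h_j\prod_{j\notin J}\cosh h_j\cdot
	s_{j_1}s_{j_2}^{-1}\cdots s_{j_{2r-1}}s_{j_{2r}}^{-1},
\end{equation}
where $J=\{j_1<\dots<j_{2r}\}$ runs over the subsets of $\{1,\dots,n\}$ of even cardinality. The $a_m$ are real, and so are the coefficients $b_k$ of $1/\fra$. This proves the first claim.

For $k\in\ZZ^n$ let $d(k)$ be the number of non-zero entries of $k$, and define
\[
	\chi(k):=\prod_{j:\,k_j\neq0}\big(i\lambda\sgn h_j\big),\qquad\text{so that}\qquad |\chi(k)|=\lambda^{d(k)}\leq1 .
\]
(Indices with $h_j=0$ may be discarded.) The idea is that $\chi$ acts almost like a character. If $k$ and $m$ have disjoint supports, then $\chi(k+m)=\chi(k)\chi(m)$. In every case $d(k+m)\geq d(k)-d(m)$, and hence
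\[|\chi(k+m)-\chi(k)\chi(m)|\leq2\lambda^{d(k)-d(m)} .\]
From \eqref{expand} and the inequality $\cosh h+\lambda^{-1}\sinh|h|\leq e^{|h|/\lambda}$ we get, for each $j$,
\[
	\sum_{m:\,m_j\neq0}|a_m|\lambda^{-d(m)}\leq\frac{\sinh|h_j|}{\lambda}\,e^{(\vartheta-|h_j|)/\lambda}
	\leq\frac{h_*}{\lambda}\,e^{\vartheta/\lambda}.
\]
Summing over the $j$ in the support of $k$ gives
\begin{equation}\label{almost}
	\Big|\sum_ma_m\chi(k+m)-\chi(k)\sum_ma_m\chi(m)\Big|
	\leq2d(k)\lambda^{d(k)}\,\frac{h_*}{\lambda}\,e^{\vartheta/\lambda}\leq Kh_*,
\end{equation}
uniformly in $k$, because $\sup_dd\lambda^d<\infty$. Again by \eqref{expand},
\begin{equation}\label{cos}
	\sum_ma_m\chi(m)=\operatorname{Re}\prod_j\big(\cosh h_j+i\lambda\sinh|h_j|\big)=\cos\lambda\vartheta+O(h_*).
\end{equation}
Indeed, the $j$th factor is $e^{i\lambda|h_j|}(1+O(h_j^2))$, and $\sum_jh_j^2\leq\vartheta h_*$. Finally, $\fra\cdot(1/\fra)=1$ implies
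\[
	1=\chi(0)=\sum_kb_k\sum_ma_m\chi(k+m).
\]
By \eqref{almost} and \eqref{cos} the inner sum is at most $|\cos\lambda\vartheta|+Kh_*$ in modulus, with a larger $K$.
\end{proof}

\subsection{Evolution across the layer}
Let $\Lambda=2e^{V/2}$ as before. With $\ell(q):=1/c(q)$, the system \eqref{qu} reads
\begin{equation}\label{side}
	q_x+\ell(q)u_t=0,\qquad u_x+z^{-2}\ell(q)q_t=0 .
\end{equation}

\begin{lemma}\label{sideways}
There are constants $K,\eps_0>0$, depending only on $\gamma$ and $V$, with the following property. Let $\zeta\in X(V,\delta)$. Let $v^1=(q^1,u^1)$ be a smooth function of $t\in\RR$ with compactly supported derivative and with $|q^1|\leq3\eta_0$. Suppose that for all $t$
\[
	m(t):=\sup_{|s-t|\leq\Lambda}\big(|\del_tv^1(s)|+|\del_t^2v^1(s)|\big)\leq\eps_0 .
\]
Then \eqref{side} has a Lipschitz solution $v=(q,u)$ on $[0,1]\times\RR$, with $v(1,\cdot)=v^1$ and with $v_t$ Lipschitz. It is smooth if $\zeta$ is smooth. Moreover:
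\begin{itemize}
\item[(a)] $|v_t(x,t)|+|v(x,t)-v^1(t)|\leq Km(t)$.
\item[(b)] Let $\hat v=(\hat q,\hat u)$ be a solution of \eqref{lin} that is a trigonometric polynomial in $\theta$. Let $t_1\in\RR$ and $c_1:=c(q^1(t_1))$. Then
\[
	|v_t(0,t_1)-\hat v(0,c_1t_1)|\leq K\sup_{|s-t_1|\leq\Lambda}|\del_tv^1(s)-\hat v(1,c_1s)|+Km(t_1)^2 .
\]
\end{itemize}
\end{lemma}

\begin{proof}
Assume first that $\zeta$ is smooth. Consider the linear system
\begin{equation}\label{PU}
	P_x+\ell G_t=R_1,\qquad G_x+z^{-2}\ell P_t=R_2,
\end{equation}
where $\ell(x,t)$ is Lipschitz and $\frac12\leq\ell\leq2$. The variables $Y_\pm:=z^{-1/2}P\pm z^{1/2}G$ satisfy
\[
	\del_xY_\pm\pm\frac\ell z\,\del_tY_\pm=-\frac{\zeta'}{4}\,Y_\mp+z^{-1/2}R_1\pm z^{1/2}R_2 .
\]
We have $\ell/z\leq\Lambda$ and $\int|\zeta'|\,dx\leq V$. Fix $t_1$, and let $\Delta$ be the triangle $|t-t_1|\leq\Lambda x$, $0\leq x\leq1$. Integrating along characteristics from $x=1$ and using Gronwall's inequality, we get
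\begin{equation}\label{gron}
	\sup_\Delta|(P,G)|\leq K\sup_{\Delta\cap\{x=1\}}|(P,G)|+K\sup_\Delta|(R_1,R_2)| ,
\end{equation}
where $K$ depends only on $V$. The same holds on each part $\Delta\cap\{x\geq x_0\}$.

Now solve \eqref{side} from $x=1$ toward $x=0$. The pair $v_t$ satisfies \eqref{PU} with $\ell=\ell(q)$ and $R=O(|v_t|^2)$. The pair $v_{tt}$ satisfies it with $R=O(|v_t||v_{tt}|+|v_t|^3)$. If $\eps_0$ is small, then \eqref{gron} and a continuity argument give
\begin{equation}\label{C2}
	|v_t|+|v_{tt}|\leq Km(t_1)\qquad\text{in }\Delta .
\end{equation}
By \eqref{side} also $|v_x|\leq Km(t_1)$ there, so $|q|\leq4\eta_0$ throughout the argument. These bounds show that the smooth solution exists on all of $[0,1]\times\RR$, and they give (a).

In $\Delta$ we have $|\ell(q)-1/c_1|\leq Km(t_1)$. By \eqref{C2}, $v_t$ therefore satisfies \eqref{PU} with the constant coefficient $\ell=1/c_1$ and with $|R|\leq Km(t_1)^2$. The function $\hat v(x,c_1t)$ satisfies the same system with $R=0$. Applying \eqref{gron} to their difference gives (b).

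For general $\zeta\in X$ choose smooth $\zeta_n\in X$ converging to $\zeta$ in $L^1$. By \eqref{C2} and \eqref{side}, the corresponding solutions and their $t$-derivatives are uniformly Lipschitz. Along a subsequence both converge locally uniformly, and the limit solves \eqref{side} almost everywhere. The solutions of \eqref{lin} for $\zeta_n$, with fixed data on $x=1$, converge uniformly to the solution for $\zeta$. Hence (a) and (b) pass to the limit.
\end{proof}

\end{document}
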